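\documentclass[a4paper, 11pt]{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{mathtools}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{conv}{Convention}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\overline{B}}
\newcommand{\Rays}{\mathcal{R}}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Geodesic metrics on boundaries of hyperbolic groups]
{Geodesic metrics on the boundaries of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the boundary of every one-ended hyperbolic group is quasisymmetric to
an approximately self-similar geodesic metric space.
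When the boundary has no cut pair, the geodesic metric can be taken to be
a visual metric for a left-invariant hyperbolic metric on the group.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The boundary $\partial G$ of a hyperbolic group $G$ carries a canonical quasisymmetry class
of metrics, called its conformal gauge.
In this paper, we answer the following question affirmatively:
if $G$ is one-ended, does the conformal gauge contain a geodesic metric?

Let us begin by recalling what is known.
A metric on $\partial G$ is \emph{visual with parameter $a$} for a hyperbolic metric $D$ on $G$
if it is comparable to $e^{-a(x|y)_D}$, where $(x|y)_D$ is the Gromov product.
Visual metrics exist for all small $a$, but they are then snowflakes of other metrics
and have no nonconstant rectifiable curves.
For one-ended $G$, the following results are available:
\begin{itemize}
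\item $\partial G$ is connected, locally connected, and has no cut point
(Bestvina--Mess~\cite{BM91}, Bowditch~\cite{Bow98}, Swarup~\cite{Swa96}).
\item Any two points lie in a connected set whose diameter is comparable to their distance
(Bonk--Kleiner~\cite{BK05b}).
If there is no local cut point, an annular version also holds (Mackay~\cite{Mac10}).
\item If the gauge contains an Ahlfors regular Loewner metric, then it contains a geodesic one
(cf.\ Heinonen--Koskela~\cite{HK98}).
This applies to uniform rank one lattices, to the building lattices of Bourdon--Pajot~\cite{BP99},
and whenever the Ahlfors regular conformal dimension exceeds one and is attained
(Bonk--Kleiner~\cite{BK05a}).
There are, however, one-ended groups with no such metric (Bourdon--Pajot~\cite{BP03}).
\end{itemize}
For doubling arcs and doubling trees, the property in the second item implies
quasisymmetric equivalence to a geodesic space
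(Tukia--V\"ais\"al\"a~\cite{TV80}, Bonk--Meyer~\cite{BM20}).
To our knowledge, the question has been open for general one-ended hyperbolic groups.
We prove the following two theorems.

\begin{thm}\label{thm:main-1}
Let $G$ be a one-ended hyperbolic group.
Then the conformal gauge of $\partial G$ contains a geodesic metric.
It can be chosen so that, for some $C \geqslant 1$ and every ball of radius $t \leqslant 1$,
some element of $G$ multiplies all distances in this ball by $1/t$, up to a factor $C$.
\end{thm}

\begin{thm}\label{thm:main-2}
Let $G$ be a one-ended hyperbolic group such that no two points disconnect $\partial G$.
Then there is a left-invariant, roughly geodesic, hyperbolic metric $D$ on $G$,
quasi-isometric to the word metrics, such that $e^{-(x|y)_D}$
is comparable to a geodesic metric on $\partial G$.
\end{thm}

By \cite{Bow98}, the hypothesis of Theorem~\ref{thm:main-2} holds unless $G$ is virtually
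a surface group or splits over a two-ended subgroup.
It holds, for instance, when $\partial G$ is a Menger curve, a Sierpi\'nski carpet,
or a sphere of dimension at least two.
No power greater than one of a geodesic metric is comparable to a metric.
Hence the supremum of the visual parameters of $D$, studied by Bonk--Foertsch~\cite{BF06},
equals $1$ and is attained.

\begin{rmk}
We make no claim about the visual metrics of a prescribed word metric.
Also, when $\partial G$ has cut pairs, our construction gives only a non-symmetric analogue of $D$.
This suffices for Theorem~\ref{thm:main-1},
but we do not know whether Theorem~\ref{thm:main-2} holds for all such groups.
\end{rmk}

Let us now describe the proof.
The obvious attempt is to raise the visual parameter until the first rectifiable curves appear.
Nothing forces these curves to join arbitrary points;
they might all lie in the limit sets of a few subgroups.
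The curves that we have to avoid lie in translates of one closed set $\Sigma$,
which is defined as a maximal invariant set (Definition~\ref{defn:Sigma}).
We deform the metric by a \emph{weight} with the following two properties
(cf.\ Definition~\ref{defn:admissible}):
\begin{itemize}
\item When the deformation parameter is large, some continuum has length zero.
\item For every value of the parameter, all continua in $\Sigma$ are infinitely long.
\end{itemize}
We show that the metric at the critical parameter is then nondegenerate and quasiconvex.

The set $\Sigma$ may separate the boundary at all scales, so one cannot ask the short continua
to miss it. Instead, we construct a second maximal invariant set, which contains a continuum
but has no continuum in common with a translate of $\Sigma$.
The weight counts the long geodesic segments that follow this second set.

\begin{rmk}
Several ingredients come from earlier work.
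Moving one good curve around by the group and filling the remaining gaps recursively is an idea of
Bonk--Kleiner~\cite{BK05a}; see also Bourdon--Kleiner~\cite{BoK13} and Kinneberg~\cite{Kin15}.
Metrics in a gauge are built from weights on balls by Carrasco Piaggio~\cite{Car13}.
Our weight is a counting function in the sense of Epstein--Fujiwara~\cite{EF97}.
Metrics obtained as linear combinations of invariant metrics
appear in Cantrell--Reyes~\cite{CR25}.
\end{rmk}

\subsection*{Outline of the paper}
Part~1 gives a criterion for the existence of a geodesic metric.
In Section~\ref{sect:boundary}, we collect estimates on the boundary and define $\Sigma$.
In Section~\ref{sect:weights}, we study the deformation associated with a weight.
In Section~\ref{sect:critical}, we prove the criterion.

Part~2 constructs a weight that satisfies it.
In Section~\ref{sect:networks}, we introduce networks.
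In Section~\ref{sect:invariant}, we study the invariant part of a neighbourhood of a network.
In Section~\ref{sect:counting}, we define the weight and prove the two theorems.
Appendix~\ref{append:continua} contains a result on continua used in Section~\ref{sect:invariant}.

\begin{conv}
Throughout, $G$ is a one-ended hyperbolic group with a word metric $d$.
We put $|g| = d(1,g)$, $F(R) = \{ g \in G \mid |g| \leqslant R \}$, and $Z = \partial G$.
We fix $\lambda > 1$ and a metric $\sigma$ of diameter $1$ on $Z$ comparable to $\lambda^{-(x|y)}$.
Balls and distances in $Z$ refer to $\sigma$.
A constant is \emph{absolute} if it depends only on these data.
We write $\lesssim$ and $\asymp$ for inequality and equality up to a multiplicative constant.

A \emph{continuum} is a compact connected set with more than one point.
We use two facts without comment.
If a continuum contains $x$ and is not contained in $\cB(x,t)$,
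then it has a subcontinuum in $\cB(x,t)$ containing $x$ and a point at distance $t$ from $x$.
Consequently, by Baire's theorem, a continuum covered by countably many closed sets
has a subcontinuum in one of them.
\end{conv}

\part{A criterion}

\section{The boundary and its invariant subsets}\label{sect:boundary}

A \emph{ray} is a geodesic sequence $(g_j)_{j \geqslant 0}$ in $G$;
it starts at $1$ unless another origin is named.
We say that $g$ \emph{lies over} $\xi \in Z$ if $g$ belongs to a ray ending at $\xi$.

\begin{lem}\label{lem:standard}
\leavevmode
\begin{enumerate}
\item For each $C \geqslant 1$, there is $R(C)$ with the following property.
If $g, g'$ lie over $\xi, \xi'$, $|g| = |g'|$, and $\sigma(\xi,\xi') \leqslant C\lambda^{-|g|}$,
then $d(g,g') \leqslant R(C)$.
\item If $g$ lies over $\xi$, then for all $x,y \in Z$, with absolute constants,
\begin{equation}\label{eq:elevator}
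\sigma(g^{-1}x, g^{-1}y) \asymp
\frac{\lambda^{|g|}\sigma(x,y)}{(1+\lambda^{|g|}\sigma(x,\xi))(1+\lambda^{|g|}\sigma(y,\xi))}.
\end{equation}
\item There is $v > 0$ such that, for $t \leqslant t'$,
a $t$-separated subset of a ball of radius $t'$ has $\lesssim (t'/t)^v$ points.
\item Each element of $G$ is bi-Lipschitz on $Z$.
The pairs of fixed points of the elements of infinite order are dense in $Z \times Z$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) and (4), see \cite{Gro87}. Statement (3) follows from Ahlfors regularity \cite{Coo93}.
For (2), combine $(x|y)_g = (x|y) + |g| - (x|g) - (y|g) + O(1)$ with
$(x|g) = \min\{|g|, (x|\xi)\} + O(1)$.
\end{proof}

We fix an absolute $R_0 \geqslant R(1)$ so large that the following holds:
if $g$ lies over $\xi$ and $|g|$ is large in terms of $|h|$,
then every ray from $h$ to a point of $\cB(\xi,\lambda^{-|g|})$ passes within $R_0$ of $g$.
We put $F_0 = F(R_0)$.

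\begin{lem}\label{lem:elevator}
There are absolute $r, \varepsilon \in (0,1)$ such that the following hold
whenever $g$ lies over $\xi$ and $t = \lambda^{-|g|}$.
\begin{enumerate}
\item We have $\sigma(g^{-1}x, g^{-1}y) \geqslant r$ if $x,y \in \cB(\xi,t)$ and
$\sigma(x,y) \geqslant t/4$, and also if $y = \xi$ and $\sigma(x,\xi) \geqslant t$.
\item If $x \in \cB(\xi,t)$ and $\sigma(g^{-1}x, g^{-1}x') < 2\varepsilon$,
then $\sigma(x,x') \leqslant t/(16\lambda)$.
\item There is a point $z(g,\xi)$ such that, for each $\eta > 0$,
\[
g\bigl(Z \smallsetminus B(z(g,\xi),\eta)\bigr) \subset \cB(\xi, C_\eta t),
\]
where $C_\eta \geqslant 2$ depends only on $\eta$.
If $t \leqslant 1/8$, then $g^{-1}\cB(\xi,2t)$ misses $B(z(g,\xi), r)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) This is immediate from \eqref{eq:elevator}.

(2) Put $u = \sigma(x,x')/t$. By \eqref{eq:elevator}, $u/(2+u) \lesssim \varepsilon$.

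(3) Take $\xi^*$ with $\sigma(\xi,\xi^*) \geqslant 1/2$ and put $z(g,\xi) = g^{-1}\xi^*$.
By \eqref{eq:elevator},
\[
\sigma(g^{-1}x, z(g,\xi)) \asymp \frac{\sigma(x,\xi^*)}{1 + \sigma(x,\xi)/t}.
\]
Both assertions follow.
\end{proof}

\begin{defn}\label{defn:invariant}
Let $E \subset Z$ be closed and let $k \geqslant 1$.
We write $\Rays_k(E)$ for the set of rays $(g_j)$ whose endpoint $\xi$ satisfies
$g_j^{-1}\xi \in E$ for all $j \geqslant 1$ in some residue class modulo $k$.
The set $I_k(E)$ of their endpoints is called the \emph{invariant part} of $E$.
\end{defn}

For each residue class, the corresponding rays form a compact set.
In particular, $I_k(E)$ is closed.
The set $\Rays_k(E)$ is stable under the shifts $(g_j)_j \mapsto (g_i^{-1}g_{i+j})_j$.

\begin{defn}\label{defn:Sigma}
Fix a finite set $P_0$ such that the balls $B(x,\varepsilon/2)$, $x \in P_0$, cover $Z$.
Let $T$ be the set of all $b \in Z$ such that, for any $x,y \in P_0$, some $h \in G$ satisfies
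\[
h(Z \smallsetminus B(b,r)) \subset B(x,\varepsilon/2), \qquad hb \in B(y,\varepsilon/2).
\]
We put $\Sigma = I_1(Z \smallsetminus T)$.
\end{defn}

\begin{lem}\label{lem:T}
\leavevmode
\begin{enumerate}
\item $T$ is open and dense in $Z$.
\item Let $b \in Z \smallsetminus G\Sigma$ and $a_1, a_2 \in Z \smallsetminus \{b\}$.
For any $x,y \in Z$, there is $h \in G$ with
$ha_1, ha_2 \in B(x,\varepsilon)$ and $hb \in B(y,\varepsilon)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) It suffices to treat one pair $(x,y)$.
The first condition says that the compact set $h^{-1}(Z \smallsetminus B(x,\varepsilon/2))$
lies in $B(b,r)$, so both conditions are open in $b$.
Let $V$ be a nonempty open set.
Take $\gamma \in G$ with repelling point in $V$ and attracting point
$\gamma^+ \in B(x,\varepsilon/2)$, and take $y' \in B(y,\varepsilon/2) \smallsetminus \{\gamma^+\}$.
For large $n$, the point $b = \gamma^{-n}y'$ lies in $V$ and satisfies the conditions with $h = \gamma^n$.

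(2) Let $(g_j)$ be a ray to $b$. Since $g_j^{-1}b \notin \Sigma$ for every $j$,
we have $g_j^{-1}b \in T$ for infinitely many $j$.
For large $j$, both $g_j^{-1}a_1$ and $g_j^{-1}a_2$ lie outside $B(g_j^{-1}b, r)$
by Lemma~\ref{lem:elevator}~(1). Now use the definition of $T$.
\end{proof}

\section{Weights and chains}\label{sect:weights}

\begin{defn}\label{defn:weight}
A \emph{weight} is a left-invariant function $c \colon G \times G \to [0,\infty)$
such that, for some constant $C$, the following two conditions hold:
\begin{itemize}
\item $|c(g,h) - c(g',h')| \leqslant C(d(g,g') + d(h,h'))$.
\item $|c(g,h) - c(g,m) - c(m,h)| \leqslant C$ if $m$ lies on a geodesic from $g$ to $h$.
\end{itemize}
It is \emph{symmetric} if $c(g,h) = c(h,g)$. We abbreviate $c(1,g)$ to $c(g)$.
\end{defn}

\begin{defn}
Let $c$ be a weight and let $s \geqslant 0$.
For distinct $x,y \in Z$, let $j(x,y)$ be the integer $j$ with
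$\lambda^{-j-1} < \sigma(x,y) \leqslant \lambda^{-j}$.
Let $c[x,y]$ be the minimum of $c(g)$ over all $g$ of length $j(x,y)$ lying over $x$ or $y$.
We put $\rho_s(x,x) = 0$ and
\[
\rho_s(x,y) = \sigma(x,y)^{1/2} e^{-s\,c[x,y]}, \qquad w_s(g) = \lambda^{-|g|/2} e^{-s\,c(g)}.
\]
\end{defn}

In the rest of Part~1, we fix a weight $c$.
Implied constants may depend on $c$ and on an upper bound for $s$, but not otherwise on $s$.

\begin{lem}\label{lem:rho}
There is $p \geqslant 1$ such that the following hold,
with constants in (2) and (3) depending also on $C$.
\begin{enumerate}
\item $\sigma^p \lesssim \rho_s \leqslant \sigma^{1/2}$.
\item If $g$ lies over $\xi$ and $x,y \in \cB(\xi, C\lambda^{-|g|})$, then
\[
\rho_s(x,y) \asymp w_s(g)\,\rho_s(g^{-1}x, g^{-1}y).
\]
In particular, $\rho_s(x,y) \asymp w_s(g)$ if also $\sigma(x,y) \geqslant \lambda^{-|g|}/C$.
\item If $x \neq y$ and $x',y' \in \cB(x, C\sigma(x,y))$, then
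\[
\left( \frac{\sigma(x',y')}{\sigma(x,y)} \right)^{p} \lesssim \frac{\rho_s(x',y')}{\rho_s(x,y)}
\lesssim \left( \frac{\sigma(x',y')}{\sigma(x,y)} \right)^{1/2}.
\]
\item Each $h \in G$ changes $\rho_s$ by a bounded factor, depending on $h$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $m$ be a centre of the triangle $(1,x,y)$. Then $c[x,y] = c(m) + O(1)$.
Since $c(m) \lesssim |m|+1$, we obtain (1).
In (2), the point $g$ is at bounded distance from a geodesic from $1$ to $m$,
and $m$ is at bounded distance from a centre of $(g,x,y)$. Hence
\[
c[x,y] = c(g) + c(g,m) + O(1) = c(g) + c[g^{-1}x, g^{-1}y] + O(1),
\]
and we conclude by \eqref{eq:elevator}.
Statement (3) follows from (1) and (2) with $|g| = j(x,y)$.
Finally, $m$ is within $O(|h|+1)$ of a centre of $(h^{-1},x,y)$, which gives (4).
\end{proof}

\begin{defn}
A \emph{chain with $n$ steps} is a sequence $X = (x_0,\dots,x_n)$ in $Z$.
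Its \emph{mesh} is $\max_i \sigma(x_{i-1},x_i)$, and its \emph{cost} is
\[
\cost_s(X) = \sum_{i=1}^n \rho_s(x_{i-1},x_i).
\]
We call $X$ \emph{long} if $\sigma(x_0,x_n) \geqslant r$.
We write $A_s(n)$ for the infimum of the costs of long chains with at most $n$ steps,
and put $A_s = \inf_n A_s(n)$.
\end{defn}

By Lemma~\ref{lem:rho}~(1), we have $A_s(n) > 0$ for every $n \geqslant 1$.

\begin{lem}\label{lem:crossing}
Let $g$ lie over $\xi$ and put $t = \lambda^{-|g|}$.
Let $X$ be a chain in $\cB(\xi,t)$ with at most $n$ steps, whose ends are at least $t/4$ apart.
Then $\cost_s(X) \gtrsim w_s(g) A_s(n)$.
\end{lem}
\begin{proof}
The chain $g^{-1}X$ is long by Lemma~\ref{lem:elevator}~(1). Apply Lemma~\ref{lem:rho}~(2).
\end{proof}

\begin{defn}
Let $\eta > 0$. A set of chains is an \emph{$\eta$-bridge system} if, for any $x,y,z \in Z$,
it contains a chain that starts in $B(x,2\varepsilon)$, ends in $B(y,2\varepsilon)$,
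and misses $B(z,\eta)$.
\end{defn}

\begin{lem}\label{lem:bridges}
Let $\eta, \tau, \kappa > 0$.
Suppose that there is an $\eta$-bridge system whose chains have mesh at most $\tau$
and cost at most $\kappa$.
Then any two points $x \neq y$ are the ends of a chain with mesh $\lesssim \tau$ and
cost $\lesssim \kappa\rho_s(x,y)$. The constants depend on $\eta$, but not on $\tau$ or $\kappa$.
\end{lem}
\begin{proof}
Take $g$ over $x$ with $|g| = j(x,y)$.
Choose a chain of the system for the triple $(g^{-1}x, g^{-1}y, z(g,x))$, and apply $g$ to it.
By Lemma~\ref{lem:elevator}~(3), the result lies in $\cB(x, C_\eta\lambda^{-|g|})$.
It therefore has mesh $\lesssim \tau$ and cost $\lesssim \kappa\rho_s(x,y)$.
By Lemma~\ref{lem:elevator}~(2), its ends $x', y'$ are within $\sigma(x,y)/16$ of $x, y$, respectively.

Repeat this with the gaps $(x,x')$ and $(y',y)$, ignoring gaps of length zero.
After $n$ rounds, there are at most $2^n$ gaps.
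They lie in $\cB(x,2\sigma(x,y))$ and have length at most $16^{-n}\sigma(x,y)$.
By Lemma~\ref{lem:rho}~(3), the sum of $\rho_s$ over them is $\lesssim 2^{-n}\rho_s(x,y)$.
Thus the chains inserted in all rounds have total cost $\lesssim \kappa\rho_s(x,y)$.
Stop when $2^{-n} \leqslant \min\{\tau,\kappa\}$, and use the remaining gaps as steps.
\end{proof}

\section{The critical parameter}\label{sect:critical}

\begin{defn}\label{defn:admissible}
A weight $c$ is \emph{admissible} if the following two conditions hold:
\begin{enumerate}[label = (A\arabic*)]
\item $A_s = 0$ for some $s$.
\item Let $s \geqslant 0$, $\Lambda > 0$, and let $K \subset \Sigma$ be a continuum.
Then there are finitely many $\xi_i \in K$ and $g_i$ over $\xi_i$ such that
the balls $\cB(\xi_i,\lambda^{-|g_i|})$ are pairwise disjoint, none of them contains $K$, and
$\sum_i w_s(g_i) \geqslant \Lambda$.
\end{enumerate}
\end{defn}

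\begin{lem}\label{lem:optimal}
Let $c$ be admissible and let $s \geqslant 0$.
Let $X_n$ be long chains with $\nu_n$ steps and mesh tending to $0$.
Suppose that $\cost_s(X_n) \to \kappa < \infty$ and that $\cost_s(X_n)/A_s(\nu_n)$ is bounded.
Then there are $\eta, C > 0$ such that, for every $\tau > 0$, there is a finite $\eta$-bridge system
whose chains have mesh at most $\tau$ and cost at most $C\kappa + \tau$.
\end{lem}
\begin{proof}
After passing to a subsequence, the ends of $X_n$ converge to points $a_1 \neq a_2$,
and $X_n$ converges in the Hausdorff topology to a continuum $K$.

Let us first prove that no $K \cap h\Sigma$ contains a continuum.
Otherwise, apply (A2) to a continuum in $h^{-1}K \cap \Sigma$.
For large $n$, each of the resulting balls contains a subchain of $h^{-1}X_n$
to which Lemma~\ref{lem:crossing} applies. The balls being disjoint, we obtain
\[
\Lambda A_s(\nu_n) \lesssim \cost_s(h^{-1}X_n) \lesssim A_s(\nu_n),
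\]
with constants independent of $\Lambda$. This is impossible for large $\Lambda$.

Let $\mathcal{K}$ be the set of all Hausdorff limits of sequences of chains $Y_n$
whose ends tend to $a_1$ and $a_2$, whose mesh tends to $0$, and which satisfy
$\limsup \cost_s(Y_n) \leqslant \kappa$.
Its members are continua, and it is closed by a diagonal argument.
By Zorn's lemma, it has a minimal member $K_0 \subset K$.
Let $(Y_n)$ be a sequence defining $K_0$.
By the previous paragraph, there is $b \in K_0 \smallsetminus (G\Sigma \cup \{a_1,a_2\})$.

Fix $x,y,z \in Z$ and take $h$ as in Lemma~\ref{lem:T}~(2).
Put $V = h^{-1}B(y,\varepsilon)$ and $z' = h^{-1}z$.
We claim that, for some $\eta' > 0$ and infinitely many $n$,
some initial or terminal subchain of $Y_n$ meets $V$ and misses $B(z',\eta')$.
Suppose not. Since $b \in V$, the chain $Y_n$ meets $V$ for large $n$.
Thus, for each $\eta'$ and all large $n$, it enters $B(z',\eta')$,
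and it misses $V$ before its first and after its last visit to this ball.
Delete all points between these two visits.
The new step has length at most $2\eta'$ and cost at most $(2\eta')^{1/2}$.
Letting $n \to \infty$ and $\eta' \to 0$, we obtain a member of $\mathcal{K}$ contained in
$K_0 \cap ((Z \smallsetminus V) \cup \{z'\})$.
A continuum has no isolated point, so this member misses $V$.
This contradicts the minimality of $K_0$ and proves the claim.

Truncate these subchains at a point of $V$, reverse them if necessary, and apply $h$.
We obtain chains from $B(x,\varepsilon)$ to $B(y,\varepsilon)$ that miss a fixed ball around $z$.
Their mesh tends to $0$, and the upper limit of their costs is at most $C_h\kappa$
by Lemma~\ref{lem:rho}~(4).
With $2\varepsilon$ in place of $\varepsilon$ and a smaller ball,
they serve all triples near $(x,y,z)$. The compactness of $Z^3$ completes the proof.
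\end{proof}

\begin{thm}\label{thm:criterion}
Let $c$ be an admissible weight.
Then, for some $s \geqslant 0$, the function $\rho_s$ is comparable to a geodesic metric on $Z$.
\end{thm}
\begin{proof}
Put $S = \{ s \geqslant 0 \mid A_s = 0 \}$. It is nonempty by (A1), and $0 \notin S$ since
$\rho_0 = \sigma^{1/2}$ is a metric. Put $s_* = \inf S$.

Let us prove that $S$ is open, so that $A_{s_*} > 0$.
Let $s \in S$. Take a long chain $X_n$ with at most $n$ steps and cost at most $2A_s(n)$.
The costs tend to $0$, and hence so do the meshes.
Lemma~\ref{lem:optimal} applies with $\kappa = 0$.
For each $\tau$, it gives a finite $\eta$-bridge system with $\rho_s$-costs at most $\tau$,
where $\eta$ does not depend on $\tau$.
For $s'$ close to $s$, the $\rho_{s'}$-costs are at most $2\tau$.
If $\tau$ is small, Lemma~\ref{lem:bridges} shows that every step can be replaced by a chain
with at most half its $\rho_{s'}$-cost. Iterating, we get $s' \in S$.

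Next, let us prove that there are long chains with arbitrarily small mesh and bounded
$\rho_{s_*}$-cost. Suppose not. Given a large $\Lambda$, take $j$ such that
every long chain with mesh at most $t = \lambda^{-j}$ has $\rho_{s_*}$-cost at least $2\Lambda+1$.
Take $s \in S$ so close to $s_*$ that $s \leqslant s_*+1$ and
$\rho_s(x,y) \geqslant \rho_{s_*}(x,y)/2$ whenever $\sigma(x,y) \geqslant t/2$.
Let $a > 0$ be the infimum of $\rho_s$ over such pairs.
We show by induction on the number of steps that every long chain $X$ has $\cost_s(X) \geqslant a$,
which contradicts $s \in S$.

We may assume that the mesh of $X$ is less than $t/2$.
Let $y_0$ be its first point, and let $y_{i+1}$ be the first point after $y_i$
at distance at least $t/2$ from $y_i$. Let $y_q$ be the last point so defined.
Together with the last point of $X$, the $y_i$ form a long chain of mesh at most $t$. Thus
\[
\sum_{i<q} \rho_s(y_i,y_{i+1}) \geqslant \Lambda,
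\]
and in particular $q \geqslant 2$.
By Lemma~\ref{lem:crossing}, Lemma~\ref{lem:rho}~(2), and the induction hypothesis,
the part of $X$ from $y_i$ to $y_{i+1}$ has cost $\gtrsim a\rho_s(y_i,y_{i+1})$.
The constant is independent of $\Lambda$ and $j$.
Hence $\cost_s(X) \geqslant a$ if $\Lambda$ was chosen large enough.

From now on, let $s = s_*$.
Since $A_s > 0$, Lemma~\ref{lem:optimal} applies to a subsequence of the chains just obtained.
By Lemma~\ref{lem:bridges},
\begin{equation}\label{eq:fine}
\parbox{0.8\linewidth}{any $x \neq y$ are the ends of chains with arbitrarily small mesh
and with cost $\lesssim \rho_s(x,y)$.}
\end{equation}

Conversely, let $X$ be any chain from $x$ to $y \neq x$, and put $t = \lambda^{-j(x,y)-1}$.
Let $(u,u')$ be the step at which $X$ first leaves $B(x,t/2)$.
If $u' \in \cB(x,t)$, then Lemma~\ref{lem:crossing} gives $\cost_s(X) \gtrsim A_s\rho_s(x,y)$.
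Otherwise $\sigma(u,u') \geqslant t/2$, and Lemma~\ref{lem:rho}~(3) gives
$\rho_s(u,u') \gtrsim \rho_s(x,y)$.
Therefore, the infimum $\delta(x,y)$ of the costs of all chains from $x$ to $y$
is a metric comparable to $\rho_s$. It induces the topology of $Z$.
By \eqref{eq:fine} and the Arzel\`a--Ascoli argument,
any $x$ and $y$ are joined by a curve of $\delta$-length $\lesssim \delta(x,y)$.
The length metric of $\delta$ is thus comparable to $\rho_s$, and it is geodesic by compactness.
\end{proof}

\part{The construction of an admissible weight}

\section{Networks}\label{sect:networks}

Fix a finite set $P$ such that the balls $B(p,r)$, $p \in P$, cover $Z$, and put $Q = F_0P$.
Since $Z$ is locally connected and has no cut point,
the complement of a point is arcwise connected.
By compactness, we can fix arcs $\alpha_1,\dots,\alpha_l$ with ends in $Q$ and a number $\eta_0 > 0$
with the following property: for any distinct $q,q' \in Q$ and any $z$ at distance at least $r$
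from both, some $\alpha_i$ joins $q$ to $q'$ and misses $B(z,2\eta_0)$.
We regard these choices as absolute.

\begin{defn}
A \emph{network} is a set $N = Q \cup N_1 \cup \dots \cup N_l$, where each $N_i$ is a continuum
that contains the ends of $\alpha_i$ and lies in the open $\eta_0$-neighbourhood of $\alpha_i$.
\end{defn}

We put $C_1 = C_{\eta_0}$ (Lemma~\ref{lem:elevator}~(3)), $R_1 = R(2C_1)$, and $F_1 = F(R_1)$.

\begin{prop}\label{prop:continuum}
Let $N$ be a network and let $N^+$ be a closed neighbourhood of $N$.
Then $I_k(F_1N^+)$ contains a continuum for all large $k$.
\end{prop}
\begin{proof}
Assume that $\lambda^{-k} \leqslant 1/8$, and put $t_n = \lambda^{-kn}$.
We construct chains $X_n$ $(n \geqslant 1)$ of mesh at most $t_n$,
beginning with a chain $X_1$ whose ends are at distance $1$.

For each point $\xi$ of $X_n$, choose $g$ over $\xi$ with $|g| = kn$,
and $p \in P$ with $\sigma(p, g^{-1}\xi) < r$.
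Then $\sigma(gp,\xi) < t_n$ by Lemma~\ref{lem:elevator}~(1).
Let $\xi'$ be the next point of $X_n$, with the choices $g'$ and $p'$.
We have $g^{-1}g' \in F_0$, so $p$ and $g^{-1}g'p'$ belong to $Q$.
Both are at distance at least $r$ from $z(g,\xi)$.
Hence they coincide, or they lie in some $N_i$ that misses $B(z(g,\xi),\eta_0)$.
In either case, $gp$ and $g'p'$ lie in a connected subset of $gN \cap \cB(\xi, C_1t_n)$.
Concatenating fine chains in these connected sets, we obtain $X_{n+1}$.

The ends move by less than $t_n$ at the $n$-th stage.
Thus a subsequence of $(X_n)$ converges to a continuum $K$.
Let $\zeta \in K$ and $n \geqslant 1$. Then $\zeta$ is within $2C_1t_{n+1}$ of $X_{n+1}$,
and hence of one of the above sets $gN \cap \cB(\xi, C_1t_n)$.
By \eqref{eq:elevator}, $\dist(g^{-1}\zeta, N) \lesssim \lambda^{-k}$,
so $g^{-1}\zeta \in N^+$ if $k$ is large.
Since $\sigma(\zeta,\xi) \leqslant 2C_1t_n$, every ray $(g_j)$ to $\zeta$ has $g_{kn} \in gF_1$.
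Therefore $g_{kn}^{-1}\zeta \in F_1N^+$, and $K \subset I_k(F_1N^+)$.
\end{proof}

The next result is needed only for Theorem~\ref{thm:main-2}.

\begin{prop}\label{prop:general-position}
Suppose that no two points disconnect $Z$.
Then there is an absolute integer $m$ with the following property.
For any finite $F \subset G$ and any $\eta > 0$, some network has an open neighbourhood $U$
such that no set $F\zeta \cap U$ $(\zeta \in Z)$ contains $m$ points at mutual distances at least $\eta$.
\end{prop}
\begin{proof}
There is an absolute $\Lambda \geqslant 4$ such that, for small $t$,
any two points at distance $t$ from a point $p$ are joined by a path in
$B(p,\Lambda t) \smallsetminus B(p,t/\Lambda)$ (cf.\ \cite{Mac10}).
Indeed, take $g$ over $p$ with $t \leqslant \lambda^{-|g|} < \lambda t$.
The images of the two points under $g^{-1}$ are at a definite distance from $g^{-1}p$ and $z(g,p)$.
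By hypothesis, local connectedness, and compactness, they are joined by a path
that stays at a definite distance from $g^{-1}p$ and $z(g,p)$.
Apply $g$ to this path.

Put $\theta = 1/(32\Lambda^2)$ and $t_n = t_0\theta^n$,
where $t_0$ is small in terms of $\eta$ and $\eta_0$.
Let $Y_n$ be a maximal $t_n/(4\Lambda)$-separated subset of $Z$.
A ball of radius $4\Lambda t_n$ contains at most $b$ points of $Y_n$, with $b$ absolute.
Select each point of each $Y_n$ independently with probability $1/2$.
Call $p \in Y_n$ a \emph{hole} if $\dist(p,Q) > t_n$ and $p$ is the only selected point of $Y_n$
in $B(p,4\Lambda t_n)$.

Fix $\nu$. For $n = 0,\dots,\nu$ in turn, modify each path $\alpha_i$ as follows.
For each hole $p \in Y_n$, replace the part between the first and the last visit to $\cB(p,t_n)$
by a path in $B(p,\Lambda t_n) \smallsetminus B(p,t_n/\Lambda)$.
The balls $B(p,\Lambda t_n)$ are disjoint, so the new path misses all the balls $B(p,t_n/\Lambda)$.
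It has the same ends as the old one and lies within $2\Lambda t_n$ of it. Since
\[
\sum_{n' > n} 2\Lambda t_{n'} \leqslant \frac{t_n}{8\Lambda},
\]
the final paths define a network $N$ that misses $B(p,t_n/(2\Lambda))$
for all $n \leqslant \nu$ and all holes $p \in Y_n$.

Choose an absolute $m'$ with $(1-2^{-b})^{m'}\theta^{-v} < 1$, and put $m = m' + \#Q$.
By Lemma~\ref{lem:standard}, there is a set $Y$ of at most $C\theta^{-v\nu}$ points,
with $C$ independent of $\nu$, such that each $\zeta \in Z$ has some $\zeta_0 \in Y$ satisfying
$\sigma(f\zeta,f\zeta_0) < t_\nu/(4\Lambda)$ for all $f \in F$.
Consider $\zeta_0 \in Y$ and $f_1,\dots,f_m \in F$ such that the points $f_i\zeta_0$
are at mutual distances at least $\eta/2$.
At least $m'$ of them are at distance at least $\eta/4$ from $Q$.
For each of these and each $n \leqslant \nu$, fix a nearest point of $Y_n$.
It is a hole with probability at least $2^{-b}$.
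These events are independent because $t_0$ is small.
Hence the probability that, for some tuple $(\zeta_0,f_1,\dots,f_m)$, none of them occurs is at most
\[
C\theta^{-v\nu} (\#F)^m (1-2^{-b})^{m'\nu},
\]
which is less than $1$ for large $\nu$.

For an outcome outside this event, no $F\zeta \cap N$ contains $m$ points at mutual distances
at least $\eta$: one of them would lie in $B(p,t_n/(2\Lambda))$ for a hole $p \in Y_n$.
By compactness, the same holds for a neighbourhood of $N$.
\end{proof}

\section{The invariant part of a thickened network}\label{sect:invariant}

\begin{defn}
Let $E \subset Z$ be closed and let $k \geqslant 1$.
We write $W_k(E) \subset G$ for the set of all vertices of the rays in $\Rays_k(E)$,
and $I_k^-(E)$ for the set of accumulation points of $W_k(E)^{-1}$ in $Z$.
\end{defn}

Note that the set of accumulation points of $W_k(E)$ itself is $I_k(E)$.

\begin{lem}\label{lem:horosphere}
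There is an absolute integer $\omega$ such that, for each $n$, there is $\eta > 0$ with the following
property for all large $j$.
Let $(h_i)_{i \in \Z}$ be a geodesic with $h_0 = 1$ and forward endpoint $\xi$, and put
\[
H = \{ u \in h_{-j}F(n) \mid j - R_1 \leqslant |u| \leqslant j + R_1 \}.
\]
Then each ball of radius $\eta$ contains $u^{-1}\xi$ for at most $\omega$ elements $u \in H$.
\end{lem}
\begin{proof}
Take an integer $n'$ large in terms of $n$, and let $j$ be large in terms of $n'$.
By the thinness of triangles and the bound on $|u|$, the $n'$-th vertex of any ray
from $u \in H$ to $\xi$ is within an absolute distance of $h_{-j+n'}$.
Put $\eta = \lambda^{-n'}$. Given $\zeta \in Z$, take $g$ over $\zeta$ with $|g| = n'$.
If $u^{-1}\xi \in B(\zeta,\eta)$, then $ug$ is within $R(1)$ of that vertex.
Thus the distinct elements $ug$ lie in a ball of absolute radius.
\end{proof}

\begin{thm}\label{thm:invariant}
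There are a closed set $E \subset Z$ and an integer $k \geqslant 1$ such that:
\begin{enumerate}
\item $I_k(E)$ contains a continuum.
\item For every $h \in G$, the set $I_k(E) \cap h\Sigma$ contains no continuum.
\item If no two points disconnect $Z$, then $I_k^-(E)$ contains no continuum.
\end{enumerate}
\end{thm}
\begin{proof}
If two points disconnect $Z$, put $U = Z$.
Otherwise, put $M = \omega m \#F_1$ and $n = R_0M + R_1$, take $\eta$ from Lemma~\ref{lem:horosphere},
and take $U$ from Proposition~\ref{prop:general-position} for $F(n)$ and $\eta$.
In both cases, $U$ is open and contains a network.

The set $Y = F_0(Z \smallsetminus T)$ is closed and nowhere dense by Lemma~\ref{lem:T}~(1),
and so is $F_1F_0Y$.
By Proposition~\ref{prop:thin}, there is a network $N \subset U$ such that
$N \cap F_1F_0Y$ contains no continuum. Then $F_0F_1N \cap Y$ contains no continuum.
By compactness, $N$ has a closed neighbourhood $N^+ \subset U$ such that
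\begin{equation}\label{eq:small}
\text{$F_0F_1N^+ \cap Y$ contains no continuum of diameter at least $r$.}
\end{equation}
Put $E = F_1N^+$ and take $k$ from Proposition~\ref{prop:continuum}. Then (1) holds.

(2) Suppose that $K \subset I_k(E) \cap h\Sigma$ is a continuum.
After passing to a subcontinuum, one residue class works for all points of $K$.
Take a large $j$ in this class, a point $\xi \in K$, and $g$ over $\xi$ with $|g| = j$.
There is a subcontinuum $K' \subset K \cap \cB(\xi,\lambda^{-j})$ such that
$g^{-1}K'$ has diameter at least $r$.
Let $\xi' \in K'$. The $j$-th vertex of a ray witnessing $\xi' \in I_k(E)$ lies in $gF_0$,
so $g^{-1}\xi' \in F_0E$.
The ray from $h$ witnessing $\xi' \in h\Sigma$ also meets $gF_0$, so $g^{-1}\xi' \in Y$.
This contradicts \eqref{eq:small}.

(3) Let $z \in I_k^-(E)$. Taking a limit of translates of rays in $\Rays_k(E)$,
we find a geodesic $(h_i)_{i \in \Z}$ from $z$ to some $\xi$, with $h_0 = 1$,
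such that $h_i^{-1}\xi \in E$ for all $i$ in one residue class.
For a given class, the points $z$ admitting such a geodesic form a closed set.
Suppose that one of these sets contains a continuum $K$.

Fix two distinct points of $K$, and take a large $j$ with $-j$ in the class.
Join the two points by a chain $z_0, z_1, \dots$ in $K$ of mesh at most $\lambda^{-j}$.
Let $g_i$ be the vertex with index $-j$, and $\xi_i$ the forward endpoint,
of the geodesic chosen for $z_i$.
Consecutive $g_i$ are within $R_0$ of each other, while the distance between the first and the last
tends to infinity with $j$. Hence $g_0F(R_0M)$ contains $M$ distinct elements $g_i$.
For each of them, there is $u_i \in g_iF_1$ with $u_i^{-1}\xi_i \in N^+$.
At least $\omega m$ of the $u_i$ are distinct.

The rays from $u_i$ to $\xi_i$ and to $\xi_0$ both pass at bounded distance from $1$.
Thus $\sigma(u_i^{-1}\xi_i, u_i^{-1}\xi_0) \lesssim \lambda^{-j}$,
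and $u_i^{-1}\xi_0 \in U$ if $j$ is large.
By Lemma~\ref{lem:horosphere}, we can choose $m$ of the points $u_i^{-1}\xi_0$
at mutual distances at least $\eta$.
They lie in $F(n)g_0^{-1}\xi_0 \cap U$, contrary to the choice of $U$.
\end{proof}

\section{The counting weight}\label{sect:counting}

Take $E$ and $k$ from Theorem~\ref{thm:invariant}.

\begin{defn}
A geodesic segment in the Cayley graph is \emph{marked} if it is a left translate
of an initial segment of a ray in $\Rays_k(E)$.
If no two points disconnect $Z$, the reverses of these segments are also called marked.
For $L \geqslant 2$ and an edge path $\gamma$ of length $|\gamma|$,
let $n_L(\gamma)$ be the maximal number of non-overlapping marked subpaths of length $L$. We put
\[
d_L(g,h) = \min_\gamma \bigl( |\gamma| - n_L(\gamma) \bigr), \qquad c_L = d - d_L,
\]
where $\gamma$ runs over the paths from $g$ to $h$.
\end{defn}

Subsegments of marked segments are marked.
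Let $W$ be the set of all $g^{-1}h$ such that a marked segment runs from $g$ to $h$,
and let $\Delta \subset Z$ be its set of accumulation points.
Then $\Delta$ is $I_k(E)$ or $I_k(E) \cup I_k^-(E)$.
In both cases, by Theorem~\ref{thm:invariant},
\begin{equation}\label{eq:Delta}
\text{no set $\Delta \cap h\Sigma$ $(h \in G)$ contains a continuum.}
\end{equation}

The following lemma is proved as in \cite{EF97}.

\begin{lem}\label{lem:counting}
There is an absolute $R_2$ such that each subpath of a path realizing $d_L$
is within Hausdorff distance $R_2$ of any geodesic with the same ends.
The function $c_L$ is a weight. It is symmetric if no two points disconnect $Z$.
\end{lem}
\begin{proof}
Let $\gamma'$ be such a subpath, from $u$ to $u'$.
Replacing it by a geodesic destroys at most $|\gamma'|/L + 2$ of the marked subpaths counted.
Hence $|\gamma'| \leqslant 2d(u,u') + 4$, and the Morse lemma gives $R_2$.
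The function $d_L$ satisfies the triangle inequality and $0 \leqslant d_L \leqslant d$.
Thus $c_L$ is nonnegative and Lipschitz.
If $m$ lies on a geodesic from $g$ to $h$, cutting a minimizing path at a vertex near $m$ gives
\[
d_L(g,h) \leqslant d_L(g,m) + d_L(m,h) \leqslant d_L(g,h) + 2R_2 + 1.
\]
The last assertion is clear.
\end{proof}

\begin{thm}\label{thm:admissible}
The weight $c_L$ is admissible for all large $L$.
\end{thm}
\begin{proof}
Let us verify (A1). Take a continuum in $I_k(E)$ and two distinct points of it.
By Lemma~\ref{lem:standard}~(3), they are joined in this continuum by a chain
of mesh at most $\lambda^{-j}$ with $\lesssim \lambda^{vj}$ steps.
A ray $(g_i)$ in $\Rays_k(E)$ satisfies $c_L(g_i) \geqslant \lfloor i/L \rfloor$.
Hence the cost of the chain is $\lesssim \lambda^{vj}e^{-sj/L}$.
This tends to $0$ if $s > Lv\log\lambda$.
Lemma~\ref{lem:crossing}, applied to a fixed small ball around one end, gives $A_s = 0$.

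Let us verify (A2). Put $F_2 = F(R_0 + 2R_2)$.
By \eqref{eq:Delta}, the set $F_2\Delta \cap F_0\Sigma$ contains no continuum.
By compactness, there is $\beta > 0$ such that every continuum in $F_0\Sigma$ of diameter at least $r$
has a point at distance at least $2\beta$ from $F_2\Delta$.

Let $K \subset \Sigma$ be a continuum, let $e$ lie over $\xi \in K$,
and suppose that $t = \lambda^{-|e|}$ is less than a quarter of the diameter of $K$.
Take a subcontinuum $K' \subset K \cap \cB(\xi,t/2)$ of diameter at least $t/2$.
Then $e^{-1}K'$ has diameter at least $r$, and it lies in $F_0\Sigma$ by shift invariance.
So there is $\xi' \in K'$ with $\dist(e^{-1}\xi', F_2\Delta) \geqslant 2\beta$.
By \eqref{eq:elevator}, for some $\theta \in (0,1/4)$ depending only on $\beta$,
\begin{equation}\label{eq:exit}
\dist(e^{-1}\zeta, F_2\Delta) \geqslant \beta \qquad (\zeta \in \cB(\xi',\theta t)).
\end{equation}
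Fix $n$, depending only on $\theta$, such that $\lfloor \theta\lambda^n/6 \rfloor \geqslant 2\lambda^{n/2}$.
The continuum $K$ has a point at distance $3i\lambda^{-n}t$ from $\xi'$
for each integer $1 \leqslant i \leqslant \theta\lambda^n/6$.
Thus $\cB(\xi',\theta t)$ contains at least $2\lambda^{n/2}$ disjoint closed balls of radius
$\lambda^{-n}t$ centred on $K$.

Start with one ball of small radius $\lambda^{-j_0}$ centred on $K$,
and repeat this construction $i$ times.
We obtain at least $(2\lambda^{n/2})^i$ disjoint balls of radius $\lambda^{-J}$, where $J = j_0 + in$.
Let $\zeta$ be one of their centres, and let $(g_j)$ be a ray to $\zeta$.
For each $j \in \{ j_0, j_0+n, \dots, J-n \}$, the construction provides an element
$e_j \in g_jF_0$ of length $j$ with $\dist(e_j^{-1}\zeta, F_2\Delta) \geqslant \beta$.

We claim that $c_L(g_{j_0}, g_J) = 0$ if $L$ is large in terms of $n$, $\beta$, and $W$.
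Otherwise, a minimizing path contains a marked segment $u_0,\dots,u_L$.
By Lemma~\ref{lem:counting}, this segment lies within $R_2$ of $\{ g_{j_0},\dots,g_J \}$,
and $u_0$ lies within $R_2$ of a geodesic from $g_{j_0}$ to $u_L$.
Hence, with absolute constants,
\[
j_0 - R_2 \leqslant |u_0|, \qquad |u_0| + L - O(1) \leqslant |u_L| \leqslant J + R_2.
\]
For large $L$, one of the above indices $j$ satisfies $|u_0| \leqslant j \leqslant |u_0| + n + R_2$,
and some $u_a$ has length $j$.
Then $u_a \in e_jF_2$ and $u_a^{-1}u_L \in W$. Therefore
\[
e_j^{-1}u_L \in F_2W, \qquad (e_j^{-1}u_L \,|\, e_j^{-1}\zeta) \geqslant L - n - O(1).
\]
The set $F_2W$ accumulates only on $F_2\Delta$.
By compactness, this forces $\dist(e_j^{-1}\zeta, F_2\Delta) < \beta$ for large $L$,
which proves the claim.

Consequently, $c_L(g_J)$ is bounded independently of $i$ and $\zeta$.
The sum of $w_s(g_J)$ over the centres is at least a positive constant times
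$(2\lambda^{n/2})^i\lambda^{-in/2} = 2^i$.
Since $n$ and $\beta$ do not depend on $K$, $s$, or $L$, this proves (A2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-1}]
By Theorems~\ref{thm:criterion} and \ref{thm:admissible}, there are $L$ and $s$ such that
the function $\rho_s$ of the weight $c_L$ is comparable to a geodesic metric.
This metric is quasisymmetric to $\sigma$ by Lemma~\ref{lem:rho}~(3).
Consider one of its balls, with centre $\xi$ and radius $t \leqslant 1$.
Along a ray to $\xi$, the numbers $w_s(g_j)$ tend to $0$ with bounded consecutive ratios,
so some $g$ over $\xi$ has $w_s(g) \asymp t$.
By Lemma~\ref{lem:rho}~(2) and (3), the ball lies in $\cB(\xi, C\lambda^{-|g|})$ for a uniform $C$,
and $g^{-1}$ multiplies its distances by $1/t$ up to a uniform factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main-2}]
Take $L$ and $s$ as above, and put $\ell = \frac{1}{2}(\log\lambda)\,d + s\,c_L$.
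This is a symmetric weight comparable to $d$.
If $m$ is a centre of a triangle $(u,g,h)$, then
\[
\ell(u,g) + \ell(u,h) - \ell(g,h) = 2\ell(u,m) + O(1).
\]
Adding a large constant to $\ell$ off the diagonal, we thus obtain a left-invariant metric $D$,
quasi-isometric to $d$, whose Gromov product at $u$ is $\ell(u,m) + O(1)$.
Since $\ell$ is additive up to a constant along $d$-geodesics, these are rough geodesics for $D$
after reparametrization, and the hyperbolicity inequality for $d$ implies that for $D$.
Finally, $e^{-(x|y)_D} \asymp \rho_s(x,y)$ for $x,y \in Z$.
\end{proof}

\appendix

\part{Appendix}

\section{Continua and nowhere dense sets}\label{append:continua}

Here we use only that $Z$ is a locally connected metric continuum without cut points.
We need the following case of the $n$-arc theorem (Whyburn~\cite{Why48}):
if $V$ is a connected open subset of $Z$, $P$ and $A$ are disjoint closed subsets of $V$,
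and no point lies on every arc in $V$ from $P$ to $A$,
then $V$ contains two disjoint arcs from $P$ to $A$.

\begin{lem}\label{lem:detour}
Let $Y \subset Z$ be closed and nowhere dense, let $\alpha$ be an arc,
and let $V$ be a connected open set with $\varnothing \neq \alpha \cap V \subset Y$.
Then $V$ contains an arc that meets $Z \smallsetminus Y$ and meets $\alpha$ exactly in its own two ends.
\end{lem}
\begin{proof}
The set $A = \alpha \cap V$ is uncountable, and $V \smallsetminus A$ has countably many components.
Choose $a \in A$ that is not the only boundary point in $V$ of any of these components.
Take arcs $P_n \subset V \smallsetminus Y$ converging to $a$.
Two disjoint arcs in $V$ from $P_n$ to $A$, suitably shortened and joined within $P_n$,
would give the desired arc.
So suppose that, for each $n$, some $w_n$ lies on every arc in $V$ from $P_n$ to $A$.
By local connectedness, $w_n \to a$.

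Let $V_n$ be a component of $V \smallsetminus \{w_n\}$ that meets $P_n$. It misses $A$.
Since $Z \smallsetminus \{w_n\}$ is connected, the closure of $V_n$ is not contained in $V$.
Hence, for a fixed small $t$ and large $n$, the set $V_n$ has a point at distance $t$ from $a$.
Along a subsequence, these points converge to some $u$,
and $u \in V_n$ for large $n$ by local connectedness.
Every arc in $V$ from $u$ to $A$ then contains these $w_n$, and therefore contains $a$.
Thus $a$ is the only boundary point in $V$ of the component of $V \smallsetminus A$ containing $u$.
This contradicts the choice of $a$.
\end{proof}

\begin{prop}\label{prop:thin}
Let $Y \subset Z$ be closed and nowhere dense, and let $U$ be a connected open set.
Then any two distinct points of $U$ lie in a continuum $N \subset U$
such that $N \cap Y$ contains no continuum.
\end{prop}
\begin{proof}
Let $\alpha$ be an arc and let $t > 0$.
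Choose interior points $a_i$ that divide $\alpha$ into very small pieces,
disjoint small subarcs $J_i$ around them,
and disjoint small connected open neighbourhoods $V_i$ of $a_i$ with $\alpha \cap V_i \subset J_i$.
Whenever $\alpha \cap V_i \subset Y$, take the arc given by Lemma~\ref{lem:detour}
and substitute it for the part of $\alpha$ between its ends.
The resulting arc has the same ends as $\alpha$, lies in a prescribed neighbourhood of $\alpha$,
and leaves $Y$ in every $V_i$.
So the components of its intersection with $Y$ have diameter less than $t$.
By compactness, the same is true for a small compact neighbourhood of this arc.

Inductively, we obtain arcs $\beta_n$ joining the two given points and compact neighbourhoods
$U \supset U_1 \supset U_2 \supset \cdots$ of $\beta_1, \beta_2, \dots$, respectively,
such that the components of $U_n \cap Y$ have diameter less than $1/n$.
Let $N$ be a Hausdorff limit of a subsequence of $(\beta_n)$.
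It is a continuum contained in every $U_n$, so it has the required property.
\end{proof}

\begin{thebibliography}{BoK13}

\bibitem[BM91]{BM91}
M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups},
J. Amer. Math. Soc. \textbf{4} (1991).

\bibitem[BF06]{BF06}
M.~Bonk and T.~Foertsch, \emph{Asymptotic upper curvature bounds in coarse geometry},
Math. Z. \textbf{253} (2006).

\bibitem[BK05a]{BK05a}
M.~Bonk and B.~Kleiner, \emph{Conformal dimension and Gromov hyperbolic groups with $2$-sphere boundary},
Geom. Topol. \textbf{9} (2005).

\bibitem[BK05b]{BK05b}
M.~Bonk and B.~Kleiner, \emph{Quasi-hyperbolic planes in hyperbolic groups},
Proc. Amer. Math. Soc. \textbf{133} (2005).

\bibitem[BM20]{BM20}
M.~Bonk and D.~Meyer, \emph{Quasiconformal and geodesic trees},
Fund. Math. \textbf{250} (2020).

\bibitem[BoK13]{BoK13}
M.~Bourdon and B.~Kleiner,
\emph{Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups},
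Groups Geom. Dyn. \textbf{7} (2013).

\bibitem[BP99]{BP99}
M.~Bourdon and H.~Pajot,
\emph{Poincar\'e inequalities and quasiconformal structure on the boundary of some hyperbolic buildings},
Proc. Amer. Math. Soc. \textbf{127} (1999).

\bibitem[BP03]{BP03}
M.~Bourdon and H.~Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov},
J. Reine Angew. Math. \textbf{558} (2003).

\bibitem[Bow98]{Bow98}
B.~H. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups},
Acta Math. \textbf{180} (1998).

\bibitem[CR25]{CR25}
S.~Cantrell and E.~Reyes,
\emph{Manhattan geodesics and the boundary of the space of metric structures on hyperbolic groups},
Comment. Math. Helv. \textbf{100} (2025).

\bibitem[Car13]{Car13}
M.~Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space},
Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{46} (2013).

\bibitem[Coo93]{Coo93}
M.~Coornaert,
\emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov},
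Pacific J. Math. \textbf{159} (1993).

\bibitem[EF97]{EF97}
D.~B.~A. Epstein and K.~Fujiwara, \emph{The second bounded cohomology of word-hyperbolic groups},
Topology \textbf{36} (1997).

\bibitem[Gro87]{Gro87}
M.~Gromov, \emph{Hyperbolic groups}, Essays in group theory,
Math. Sci. Res. Inst. Publ., vol.~8, Springer, 1987.

\bibitem[HK98]{HK98}
J.~Heinonen and P.~Koskela, \emph{Quasiconformal maps in metric spaces with controlled geometry},
Acta Math. \textbf{181} (1998).

\bibitem[Kin15]{Kin15}
K.~Kinneberg, \emph{Rigidity for quasi-M\"obius actions on fractal metric spaces},
J. Differential Geom. \textbf{100} (2015).

\bibitem[Mac10]{Mac10}
J.~M. Mackay, \emph{Spaces and groups with conformal dimension greater than one},
Duke Math. J. \textbf{153} (2010).

\bibitem[Swa96]{Swa96}
G.~A. Swarup, \emph{On the cut point conjecture},
Electron. Res. Announc. Amer. Math. Soc. \textbf{2} (1996).

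\bibitem[TV80]{TV80}
P.~Tukia and J.~V\"ais\"al\"a, \emph{Quasisymmetric embeddings of metric spaces},
Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{5} (1980).

\bibitem[Why48]{Why48}
G.~T. Whyburn, \emph{On $n$-arc connectedness},
Trans. Amer. Math. Soc. \textbf{63} (1948).

\end{thebibliography}

\end{document}
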